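# Maltsev Constraints in Matrix Multiplication Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a Maltsev operation on a finite set. Lagerkvist recently showed that an $n$-variable CSP instance $I$ whose relations are preserved by this operation can be solved in time $O(n^2\|I\|)$. We give a deterministic algorithm with running time $O(n^{\omega-1+\varepsilon}\|I\|)$ and a zero-error algorithm with expected running time $O(\|I\|+n^{\omega+\varepsilon})$, where $\omega\le 9/4$ is the exponent of matrix multiplication. Both rest on a procedure that imposes many constraints simultaneously, in a constant number of rounds of linear algebra over finite fields.

## 1. Introduction

Fix a set $D$ with $d\ge2$ elements and a *Maltsev operation* $\varphi\colon D^3\to D$, that is, one satisfying $\varphi(x,x,y)=\varphi(y,x,x)=y$. An instance $I$ of $\mathrm{CSP}(\mathrm{Inv}(\varphi))$ has $n$ variables and $m$ constraints $(Q_j,S_j)$. The scope $Q_j$ is a list of $k_j$ variables. The relation $S_j\subseteq D^{k_j}$ is closed under $\varphi$ and is given as a table. Arities are unrestricted, and $\|I\|=n+\sum_j k_j|S_j|$. To *solve* $I$ is to output a solution or report that none exists.

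### Previous results

Bulatov and Dalmau [3] gave the standard polynomial-time algorithm, which takes roughly $O(n^8m)$ time for a fixed finite language. Dyer and Richerby [8] obtained $O(n^4m)$. The best bound we know is Lagerkvist's $O(d^5n^2\|I\|)$ [12], which is $O(n^2m)$ for a finite language. Skipping implied constraints, as in the kernelization of Lagerkvist and Wahlström [13], turns the latter bound into $O(mn+n^3)$. All these algorithms add one constraint at a time, and none of the bounds is subcubic when $m\ge n$.

### New results

We use a word RAM with $\Theta(\log\|I\|)$-bit words. Let $\omega$ be the largest matrix multiplication exponent over $\mathbb Q$ and the fields with at most $d^2$ elements. OpenAI's recent bound $\omega\le9/4$ [16] holds over every field [7]. We use it only to state numerical exponents.

**Theorem 1.** For every fixed $\varphi$ and $\varepsilon>0$, an instance $I$ of $\mathrm{CSP}(\mathrm{Inv}(\varphi))$ can be solved

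- **(a)** deterministically in time $O(n^{\omega-1+\varepsilon}\|I\|)$;
- **(b)** by a zero-error randomized algorithm in expected time $O(\|I\|+n^{\omega+\varepsilon})$.

| | Arbitrary tables | Finite language, $m\ge n$ |
|---|---|---|
| Lagerkvist [12] | $n^2\Vert I\Vert$ | $n^2m$ |
| Theorem 1(a) | $n^{5/4+\varepsilon}\Vert I\Vert$ | $n^{5/4+\varepsilon}m$ |
| Theorem 1(b) | $\Vert I\Vert+n^{9/4+\varepsilon}$ | $m+n^{9/4+\varepsilon}$ |

For finite languages, (a) matches fast dense Gaussian elimination on $m$ equations in $n$ unknowns, up to the factor $n^\varepsilon$. Bound (b) is linear in the input size once $\|I\|\ge n^{\omega+\varepsilon}$. The improvement is for fixed domains: our constants are at least exponential in $d$, whereas those of [12] are polynomial.

Theorem 1 is derived from the algorithm behind the next result.

**Theorem 2.** Let $N=n+\sum_jk_j$. Then $I$ can be solved deterministically in time $O(\|I\|+N^{\omega+\varepsilon})$. Moreover, $\mathrm{CSP}(\mathrm{Inv}(\varphi))$ is in logspace-uniform $\mathrm{NC}^2$.

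Bodirsky and Moorhead [2] list membership in NC as open and settle the conservative case. A recent preprint of Delic and Syed [6] announces membership in $\mathrm{DET}\subseteq\mathrm{NC}^2$ for finite languages. Our proof is independent of that work and allows unbounded arities.

### Method and credit

We represent a relation by a *chart*, which parametrizes it by boundedly many layers of freely choosable values. One layer is governed by linear algebra (Section 4). Using this, we can change the chart so that prescribed quantities come first (Section 5). We put quantities that detect violated constraints first and fix their values. Every violated constraint then makes progress, so boundedly many rounds suffice (Section 6). A canonical probability measure on Maltsev algebras (Section 7) lets us reduce the number and the arities of the constraints (Section 8).

Forks and moves come from [3, 12]. Processing a whole semisimple layer at once is an idea from parallel permutation group algorithms [14]. The linear structure of minimal abelian congruences is classical; see [9, 11, 4]. Lemma 3 is a variant of the modular form of Jónsson's lemma [9], and Lemma 5 is an analogue of Baer's classification of primitive groups [1]. Our sampling of constraints is in the style of Clarkson [5].

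## 2. Algebraic tools

An *algebra* is a nonempty finite set with a Maltsev operation, always written $\varphi$. We write $C\le B$ for a nonempty subalgebra, $t/\alpha$ for a congruence class, and $0,1$ for the least and greatest congruences. An *atom* is a minimal nonzero congruence. An algebra is *subdirectly irreducible* (SI) if it has exactly one atom, its *monolith*.

We use the following standard facts [9].

**(A1)** Congruences permute and form a modular lattice. Every reflexive subalgebra of $B^2$ is a congruence. Hence the congruence generated by $(a,b)$ consists of the pairs $(p(a),p(b))$, where $p$ is a unary polynomial.

**(A2)** Let $\xi\colon R\to B$ be a surjective homomorphism and $\alpha$ a congruence of $R$. Then $\xi(\alpha)$ is a congruence, generated by the image of any generating set of $\alpha$, and
$$\xi(t/\alpha)=\xi(t)/\xi(\alpha)\qquad(t\in R).$$
The interval from $\alpha\wedge\ker\xi$ to $\alpha$ is isomorphic to the interval from $0$ to $\xi(\alpha)$.

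**(C1)** The commutator $[\alpha,\beta]$ is symmetric, monotone, contained in $\alpha\wedge\beta$, and preserved by surjective homomorphisms. There is a largest congruence $\zeta$ with $[\mu,\zeta]=0$, written $(0:\mu)$.

**(C2)** Suppose $\mu$ is *abelian*, that is, $[\mu,\mu]=0$. Then each class $o/\mu$ is an abelian group with zero $o$, on which $\varphi(x,y,z)=x-y+z$. A unary polynomial $p$ restricts to a group homomorphism from $o/\mu$, with zero $o$, to $p(o)/\mu$, with zero $p(o)$.

**(C3)** If $[\alpha,\beta]=0$, then $\varphi$ is a homomorphism on the algebra $\{(a,b,c):a\,\alpha\,b\,\beta\,c\}$.

For completeness, (C3) follows from the term condition. Take triples $\mathbf a\,\alpha\,\mathbf b\,\beta\,\mathbf c$ and write $f$ for the basic operation applied to a triple. Put
$$w=\varphi(f\mathbf a,f\mathbf b,f\mathbf c),\qquad T(\mathbf x,\mathbf y)=\varphi\bigl(f(\varphi(\mathbf x,\mathbf b,\mathbf y)),\,\varphi(f\mathbf x,f\mathbf b,f\mathbf y),\,w\bigr).$$
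Then $T(\mathbf b,\mathbf b)=T(\mathbf b,\mathbf c)$, so $T(\mathbf a,\mathbf b)=T(\mathbf a,\mathbf c)$. This says that $w=f(\varphi(\mathbf a,\mathbf b,\mathbf c))$.

Call an SI algebra with monolith $\mu$ *sharp* if $(0:\mu)\le\mu$. If $\mu$ is nonabelian, then $(0:\mu)=0$, so the algebra is sharp.

**Lemma 3.** Let $\psi\colon R\to B$ be a homomorphism onto a sharp algebra with monolith $\mu$. Let $\eta_1,\dots,\eta_r$ be congruences whose meet is contained in $\ker\psi$.

- **(a)** Some $\eta_i$ has at least $|B|$ classes.
- **(b)** If $\mu$ is nonabelian, some $\eta_i$ is contained in $\ker\psi$.

*Proof.* Let $i$ be least with $\eta_1\wedge\dots\wedge\eta_i\le\ker\psi$. Put $\eta=\eta_i$ and $\alpha=\bigwedge_{j<i}\eta_j$. Then $\psi(\alpha)\ge\mu$ and $[\psi(\alpha),\psi(\eta)]\le\psi(\alpha\wedge\eta)=0$. Hence $\psi(\eta)\le(0:\mu)\le\mu$. If $\mu$ is nonabelian, this gives $\psi(\eta)=0$, proving (b).

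By (A2), each $\mu$-class lies in the image of one $\alpha$-class. So we can choose preimages $t_b$ of the elements $b\in B$ such that $b\,\mu\,b'$ implies $t_b\,\alpha\,t_{b'}$. If $t_b\,\eta\,t_{b'}$, then $b\,\mu\,b'$, so $(t_b,t_{b'})\in\alpha\wedge\eta$ and $b=b'$. This proves (a). ∎

**Lemma 4.** Let $\xi_j\colon R\to B_j$ be homomorphisms onto SI algebras, with kernels $\theta_j$. Let $\Theta$ be a congruence such that every $\xi_j(\Theta)$ is the monolith of $B_j$. Call $j$ *abelian* if that monolith is abelian. Say that $j$ *depends on* a set $H$ of indices if $\Theta\wedge\bigwedge_{i\in H}\theta_i\le\theta_j$.

- **(a)** A nonabelian $j$ depends on $H$ if and only if $\theta_i=\theta_j$ for some $i\in H$.
- **(b)** An abelian $j$ that depends on $H$ depends on the abelian members of $H$.

*Proof.* (a) Suppose $j$ depends on $H$. Since $\Theta\not\le\theta_j$, Lemma 3(b) gives $\theta_i\le\theta_j$ for some $i\in H$. Every congruence strictly above $\theta_i$ contains $\Theta$, so equality holds. The converse is clear.

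(b) Take $H$ minimal and suppose $i\in H$ is nonabelian. Put $\alpha=\Theta\wedge\bigwedge_{l\in H\setminus\{i\}}\theta_l$. Then $\alpha\wedge\theta_i\le\alpha\wedge\theta_j<\alpha$. By (A2), the interval from $\alpha\wedge\theta_i$ to $\alpha$ has length at most one. Thus $\alpha\wedge\theta_j\le\theta_i$, so $i$ depends on $(H\setminus\{i\})\cup\{j\}$. Since $\theta_i\ne\theta_j$, part (a) gives $\theta_i=\theta_l$ for another $l\in H$. This contradicts minimality. ∎

**Lemma 5.** Let $C\le B$ with $C\ne B$. Then one of the following holds.

- **(I)** There is a homomorphism $\psi$ from $B$ onto a sharp algebra $B'$ such that $\psi(C)\ne B'$ and $\psi(C)$ meets every class of the monolith.
- **(II)** There are homomorphisms $\psi,\psi'$ from $B$ onto one SI algebra $B'$ with nonabelian monolith. They have different kernels, agree on $C$, and agree everywhere modulo the monolith.

*Proof.* Factor out a congruence that is maximal subject to the image of $C$ being proper. We may then assume that $C$ meets every class of every nonzero congruence.

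Let $\mu$ be any atom and let $\zeta=(0:\mu)$. Put
$$\gamma=\{(b,\varphi(b,c,c')):\ b\in B,\ c,c'\in C,\ b\,\mu\,c\,\zeta\,c'\}.$$
By (C3), $\gamma$ is a subalgebra of $B^2$. It is reflexive because $C$ meets every $\mu$-class, so it is a congruence. If $b\in C$, then $\varphi(b,c,c')\in C$. Hence $C$ is a union of $\gamma$-classes, which forces $\gamma=0$.

Taking $b=c$ now shows that $C$ meets each $\zeta$-class at most once. If $0\ne\nu\le\zeta$, then $C$ meets every $\nu$-class, so $\nu=\zeta$. Thus either $\zeta=0$, or $\zeta$ is an atom and $C$ is a transversal of it.

If $\mu$ is the only atom, then $B$ is sharp and (I) holds with $\psi$ the identity.

Otherwise let $\mu'$ be another atom. Since $[\mu,\mu']\le\mu\wedge\mu'=0$, the preceding argument gives $(0:\mu)=\mu'$ and $(0:\mu')=\mu$. So $C$ is a transversal of both. Let $\psi,\psi'\colon B\to C$ be the retractions with kernels $\mu,\mu'$.

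A congruence strictly above $\mu'$ does not centralize $\mu$, so it contains $\mu$. Therefore $C\cong B/\mu'$ is SI, with monolith $(\mu\vee\mu')|_C$. This monolith is nonabelian, because it is the image of $\mu$ and $[\mu,\mu]=\mu$. Finally, $\psi(b)\,\mu\,b\,\mu'\,\psi'(b)$ for every $b$. So (II) holds. ∎

## 3. Charts

Fix $\tau$ with $\omega<\tau\le3$. Two $N\times N$ Boolean matrices, or two such matrices over a field with at most $d^2$ elements, can be multiplied in time $O(N^\tau)$.

"Bounded" means bounded in terms of $d$. Each construction below may enlarge the implied constants. This is harmless, because constructions are nested only a number of times fixed in advance by $d$.

In Sections 3–6, $R\le A_1\times\dots\times A_N$, where each $|A_i|\le d$.

### Features and programs

A *feature* is a homomorphism $\xi\colon R\to B_\xi$, with $|B_\xi|\le d^2$, that depends on at most two coordinates. It is stored as these coordinates and bounded-size tables. Its *quotients* are the features $\xi/\gamma\colon R\to B_\xi/\gamma$.

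A *view* $X$ is a list of $O(N)$ features. We write $X(t)$ for the list of their values and $\ker X$ for the meet of their kernels. Inclusion of views ignores order.

Given $O(N)$ tuples and a feature $\xi$, we can find in time $O(N)$ all values of $\xi$ on the subalgebra they generate, with a tuple attaining each value. To do so, keep one tuple per value and close under $\varphi$. Whenever generators of $R$ are known, we shrink the targets so that all features are surjective.

A *program* is a sequence of boundedly many *stages* acting on strings of $O(N)$ symbols from a bounded alphabet. Each stage appends new symbols in one of three ways.

- *Local:* each new symbol is a stored function of boundedly many old symbols, in stored positions.
- *Linear:* a stored matrix over a field with at most $d^2$ elements is applied to a list of old symbols.
- *Lookup:* lists of old symbols are looked up in stored tries, which return stored tuples. The queries and answers have total length $O(N)$.

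A program can be run on $O(N)$ inputs in total time $O(N^\tau)$, since each linear stage becomes one matrix product. Tries are shared between programs and are never copied.

A *lifter* for a view $X$ is a program $E$ with $E(X(t))\in t/\ker X$ for all $t\in R$. Nothing is required of it on other inputs.

### Free and thin views

Let each feature $\xi$ of a view $L$ carry a congruence $\rho_\xi$ of $B_\xi$. We call $L$ *free over* a congruence $\Theta$ if
$$L(t/\Theta)=\prod_{\xi\in L}\xi(t)/\rho_\xi\qquad\text{for all }t\in R.$$

**Definition.** A *chart* of $R$ consists of boundedly many views $L_1,\dots,L_h$, its *layers*, and programs $E_0,\dots,E_h$. With $L_{\le s}=L_1\cup\dots\cup L_s$ and $\Theta_s=\ker L_{\le s}$, we require that

- $L_s$ is free over $\Theta_{s-1}$;
- $E_s$ is a lifter for $L_{\le s}$;
- $\Theta_h=0$.

Here $\Theta_0=1$, so $E_0$ outputs an element of $R$.

A view $Y$ of surjective features is *thin over* $\Theta$ if $\xi(\Theta)$ is zero or an atom for every $\xi\in Y$. Thinness persists when $\Theta$ decreases. The *greedy basis* of $Y$ over $\Theta$ consists of those $\xi\in Y$ for which $\alpha_\xi\not\le\ker\xi$, where $\alpha_\xi$ is the meet of $\Theta$ and the kernels of the earlier features.

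**Lemma 6.** If $Y$ is thin over $\Theta$, its greedy basis $P$ satisfies $\Theta\wedge\ker P=\Theta\wedge\ker Y$. It is free over $\Theta$, with $\rho_\xi=\xi(\Theta)$.

*Proof.* The first claim is immediate. For $\xi\in P$ we have $0\ne\xi(\alpha_\xi)\le\xi(\Theta)$, so these congruences are equal. By (A2), we can change the $\xi$-value of any tuple arbitrarily within its $\rho_\xi$-class without leaving its $\alpha_\xi$-class. Do this for the members of $P$ in order. ∎

Let $L$ be free over $\Theta$, let $\xi\in L$, and let $a\,\rho_\xi\,b$ in $\xi(R)$. A *fork* for $(\xi,a,b)$ is a pair $(u,v)\in\Theta$ with $\xi(u)=a$ and $\xi(v)=b$, on which all other features of $L$ agree. If $\xi(t)=a$, the *move* $t\mapsto\varphi(t,u,v)$ changes the value of $\xi$ to $b$ and preserves the rest of $L$. It stays within a class of the congruence generated by $(u,v)$. Consequently:

**(F)** If $t\,\Theta\,t'$, then moves along forks for the features of $L$ on which $t,t'$ differ take $t$ into the class of $t'$ modulo $\Theta\wedge\ker L$.

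**Lemma 7.** From a chart of $R$ we can compute in time $O(N^\tau)$:

- $O(N)$ generators of $R$;
- a chart in which each $L_s$ is thin over $\Theta_{s-1}$;
- for each $\Theta_s$ of that chart, $O(N)$ pairs generating it as a congruence.

*Proof.* We construct sets $G_s$ such that the generated subalgebra $\langle G_s\rangle$ meets every $\Theta_s$-class. Let $G_0$ contain the output of $E_0$.

Suppose $G_{s-1}$ is known, and let $\xi\in L_s$. By freeness, $\xi(R)$ is the union of the $\rho_\xi$-classes that meet $\xi(\langle G_{s-1}\rangle)$. For each such class, find a tuple $u$ with $\xi(u)$ in it. For each $b$ in the class, replace the $\xi$-entry of $L_{\le s}(u)$ by $b$ and apply $E_s$, obtaining $u_b$. Freeness makes these $O(N)$ inputs valid.

The pairs $(u_a,u_b)$ provide forks for all triples $(\xi,a,b)$. Add all tuples $u_b$ to $G_{s-1}$ to obtain $G_s$. By (F), $G_s$ has the required property, and $\Theta_{s-1}$ is generated by these forks together with $\Theta_s$. Since $\Theta_h=0$, we obtain generators of $R$ and of every $\Theta_s$.

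Now make the features surjective. For each $\xi\in L_s$, choose a chain $\rho_\xi=\gamma_0\ge\dots\ge\gamma_{d^2}=0$ whose steps are covers or equalities. Replace $L_s$ by $d^2$ layers, of which the $i$th consists of the features $\xi/\gamma_i$ with congruences $\gamma_{i-1}/\gamma_i$. These layers are free and thin. Their lifters choose a representative of each given $\gamma_i$-class and call $E_s$. Finally, repeat the first part of the proof for the new chart. ∎

**Lemma 8.** Given a table for $S\le A_1\times\dots\times A_k$, we can build a chart of $S$ in time $O(k|S|)$. It has $d$ layers of at most $k$ features each, and its lifters are lookups.

*Proof.* For each $i$, choose congruences $1=\gamma_{i,0}\ge\dots\ge\gamma_{i,d}=0$ of $\mathrm{pr}_iS$ whose steps are covers or equalities. The view $Y_s=(\mathrm{pr}_i/\gamma_{i,s})_{i\le k}$ is thin over $\ker Y_{s-1}$. Let $L_s$ be its greedy basis, which is free by Lemma 6.

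To compute the layers, refine the partition of the rows by one feature at a time, and keep a feature if it splits a block. This costs $O(|S|)$ per feature. The successive partitions form a trie. A pointer to one row at each node provides the lifters. ∎

The next lemma imposes conditions on the free values in one layer.

**Lemma 9.** Suppose we are given a chart of $R$, a layer $L_s$, a sublist $L'\subseteq L_s$, and the following data:

- for each $\xi\in L'$, a subalgebra $C_\xi\le B_\xi$ that meets every $\rho_\xi$-class;
- for each $\xi\in L_s\setminus L'$, a feature $\hat\xi\in L'$ and a homomorphism $\iota_\xi\colon B_{\hat\xi}\to B_\xi$ with $\iota_\xi(\hat\xi(t))\,\rho_\xi\,\xi(t)$ for all $t\in R$.

Let $R'$ consist of the $t\in R$ with $\xi(t)\in C_\xi$ for $\xi\in L'$ and $\xi(t)=\iota_\xi(\hat\xi(t))$ for $\xi\in L_s\setminus L'$. Then $R'$ is a nonempty subalgebra, and we can compute a chart of it in time $O(N^\tau)$.

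*Proof.* The set $R'$ is closed under $\varphi$ and is a union of $\Theta_s$-classes. Given $t\in R$, choose arbitrary values $c_\xi\in C_\xi\cap(\xi(t)/\rho_\xi)$ for $\xi\in L'$. For the other $\xi\in L_s$, put $c_\xi=\iota_\xi(c_{\hat\xi})$.

By freeness, some $t'\in t/\Theta_{s-1}$ has the chosen values on $L'$. Hence $c_\xi\,\rho_\xi\,\xi(t')\,\rho_\xi\,\xi(t)$ also for $\xi\notin L'$. By freeness again, some tuple in $t/\Theta_{s-1}$ has $L_s$-values $c$. This tuple lies in $R'$.

So $R'$ meets every $\Theta_{s-1}$-class, and $L'$, with targets $C_\xi$, is free on $R'$. On $R'$ it determines $L_s$. Replace $L_s$ by $L'$. The earlier layers stay free because $R'$ meets every $\Theta_{s-1}$-class. The later layers stay free because $R'$ is a union of $\Theta_s$-classes.

For $i\ge s$, the new $i$th lifter fills in the values on $L_s\setminus L'$ and calls $E_i$. For $i<s$, it calls $E_i$ to obtain $t\in R$, chooses $c$ as above by local stages, and returns $E_s(L_{\le s-1}(t),c)$. ∎

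## 4. A thin layer is linear algebra

Within a $\Theta$-class, the values of a thin view are functions of the values of its greedy basis. We show that, after local changes of coordinates, these functions are linear, with a coefficient matrix that is the same for all classes.

**Lemma 10.** Suppose we are given $O(N)$ generators of $R$, a set $\Pi$ of $O(N)$ pairs generating a congruence $\Theta$, and a view $Y$ thin over $\Theta$. In time $O(N^\tau)$ we can compute the greedy basis $P$ of $Y$, and a program that maps $(t,P(t'))$ to $Y(t')$ whenever $t\,\Theta\,t'$.

*Proof.*

**Step 1: reduction to SI targets.** If $\xi(\Theta)=0$, then $\xi(t')=\xi(t)$, and we discard $\xi$. Otherwise let $\mu=\xi(\Theta)$, and choose $\gamma$ maximal with $\gamma\wedge\mu=0$. Every congruence strictly above $\gamma$ contains $\mu$. Hence $B_\xi/\gamma$ is SI, and its monolith is the image of $\Theta$.

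Since $\gamma\wedge\mu=0$, the value $\xi(t')$ is determined by $\xi(t)$ and $\xi(t')/\gamma$. We may therefore replace $\xi$ by $\xi/\gamma$ without changing the greedy basis. We now have features $\xi_j\colon R\to B_j$ with monoliths $\mu_j=\xi_j(\Theta)$, as in Lemma 4.

**Step 2: pairs of features.** Compute all joint images $R_{ij}=(\xi_i,\xi_j)(R)$. For each pair of values $(a,b)$, one Boolean matrix product finds all $(i,j)$ for which some generator has these values. Closing under $\varphi$ then takes constant time per pair $(i,j)$.

Two features have the same kernel exactly when $R_{ij}$ is the graph of a bijection. By Lemma 4(a), a nonabelian feature is in $P$ exactly when it is the first with its kernel. The other nonabelian values are obtained through these bijections. By Lemma 4(b), we may now consider the abelian features alone.

**Step 3: modules.** The large objects in this step are used only in the analysis. For $t\in R$, let $M_j(t)$ be the group $\xi_j(t)/\mu_j$ with zero $\xi_j(t)$, and put
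$$M_j=\bigoplus_{t\in R}M_j(t).$$
A unary polynomial $p$ of $R$ induces a polynomial $p_j$ of $B_j$. By (C2), it gives a homomorphism $M_j(t)\to M_j(p(t))$.

Let $\Lambda$ be the free ring on symbols $\langle p,t\rangle$. Let $\langle p,t\rangle$ act on $M_j$ by this homomorphism on the summand $M_j(t)$, and by zero on the other summands. This makes $M_j$ a nonzero $\Lambda$-module.

We claim that $M_j$ is simple. Using the operators $\langle\mathrm{id},t\rangle$, a nonzero submodule contains some nonzero $x\in M_j(t)$. Let $y\in M_j(t')$ be arbitrary. Since $\mu_j$ is an atom, (A1) gives a polynomial of $B_j$ that sends $\xi_j(t)$ to $\xi_j(t')$ and $x$ to $y$. Lift it to a polynomial $q$ of $R$, and put $p(z)=\varphi(q(z),q(t),t')$. Then $p_j=q_j$ and $p(t)=t'$. So $\langle p,t\rangle x=y$, proving the claim.

**Step 4: homomorphisms are local.** A module homomorphism $M_i\to M_j$ is a family of additive maps $h_t\colon M_i(t)\to M_j(t)$ satisfying
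$$h_{p(t)}\circ p_i=p_j\circ h_t\qquad\text{for all }p,t.$$
Suppose $t,t'$ agree on $\xi_i$ and $\xi_j$. The polynomial $p(z)=\varphi(z,t,t')$ sends $t$ to $t'$ and induces the identity on $B_i$ and $B_j$. So $h_t=h_{t'}$.

Thus the family is indexed by $R_{ij}$, and the displayed condition involves only the unary polynomials of $R_{ij}$. We can therefore list all homomorphisms $M_i\to M_j$ in constant time from $R_{ij}$.

Partition the indices by the isomorphism type of $M_j$. In each class $J$, choose a representative $M=M_{j_0}$ and isomorphisms $h_j\colon M_j\to M$. By Schur's lemma and Wedderburn's theorem, $\mathbb F=\mathrm{End}(M)$ is a finite field. Every $M(t)$ is an $\mathbb F$-vector space and some $M(t)$ is nonzero, so $|\mathbb F|\le d^2$. Embed each $M(t)$ linearly in $\mathbb F^{d^2}$, in a way that depends only on $\xi_{j_0}(t)$.

**Step 5: the pairs in $\Pi$ suffice.** For $t\,\Theta\,t'$, put
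$$w(t,t')=(\xi_j(t'))_j\in\bigoplus_jM_j(t).$$
For fixed $t$, these vectors form a subgroup $W(t)$, because $t/\Theta$ is closed under $\varphi$. Also $\langle p,t\rangle w(t,t')=w(p(t),p(t'))$. Thus $W=\bigoplus_tW(t)$ is a submodule of $\bigoplus_jM_j$.

Let $W'$ be the submodule generated by the vectors $w(t,t')$ with $(t,t')\in\Pi$. Consider the relation $\{(t,t')\in\Theta:w(t,t')\in W'\}$. It is reflexive, contains $\Pi$, and is preserved by unary polynomials. If $t,t',t''$ lie in one $\Theta$-class and $p(z)=\varphi(z,t',t)$, then
$$w(t,t'')-w(t,t')=\langle p,t'\rangle\,w(t',t'').$$
This shows that the relation is transitive and, taking $t=t''$, symmetric. So it is a congruence and equals $\Theta$. Hence $W'=W$.

**Step 6: elimination.** An index $j\in J$ depends on a set $H$ exactly when every $w\in W$ that vanishes on $H$ has $w_j=0$. In that case $w_j$ is a homomorphic function of $(w_i)_{i\in H}$. This homomorphism extends to the whole semisimple module $\bigoplus_{i\in H}M_i$. By Schur's lemma, there are $\lambda_i\in\mathbb F$ with
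$$h_j(w_j)=\sum_{i\in H\cap J}\lambda_i\,h_i(w_i)\qquad\text{for all }w\in W.\tag{1}$$
Conversely, (1) implies dependence. By Step 5, (1) is equivalent to $v_j=\sum_i\lambda_iv_i$, where
$$v_j=\bigl(h_j(w(t,t')_j)\bigr)_{(t,t')\in\Pi}\in\mathbb F^{O(N)}.$$

So the part of $P$ in $J$ is the lexicographically first basis among the vectors $v_j$, $j\in J$. This basis, and the coefficients expressing the other vectors in it, can be read from a reduced echelon form. For an $a\times b$ matrix of rank $r\ge1$, that form is computable in time $O(abr^{\tau-2})$ [10]. The total cost is $\sum_JO(N|J|^{\tau-1})=O(N^\tau)$.

The program applies (1) to $w=w(t,t')$. By Step 4, local stages convert between $\xi_j(t')$ and $h_j(w_j)\in\mathbb F^{d^2}$, using only $\xi_j(t)$ and $\xi_{j_0}(t)$. The coefficients form one block-diagonal $O(N)\times O(N)$ matrix for each field order, so boundedly many linear stages suffice. ∎

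## 5. Changing the chart

A *handle* for a view $X$ consists of a lifter $E_X$ and $O(N)$ pairs generating $\ker X$.

**Lemma 11.** Let $X\subseteq Z\subseteq Y$ be views, with $Y$ thin over $\ker X$. From $O(N)$ generators of $R$ and handles for $X$ and $Y$, we can compute a handle for $Z$ in time $O(N^\tau)$.

*Proof.* Order $Y$ so that $Z$ comes first, and apply Lemma 10 with $\Theta=\ker X$. Then
$$\ker Y=\Theta\wedge\ker P,\qquad \ker Z=\Theta\wedge\ker(P\cap Z).$$
Compose the program of Lemma 10 with $E_Y$, and call the result $\Phi$. By Lemma 6, for any $u\in R$ and $b\in\prod_{\xi\in P}\xi(u)/\rho_\xi$, the tuple $\Phi(u,b)$ lies in $u/\Theta$ and has $P$-values $b$.

On input $Z(t)$, the new lifter computes $u=E_X(X(t))$. It puts $b_\xi=\xi(t)$ for $\xi\in P\cap Z$ and $b_\xi=\xi(u)$ for $\xi\in P\setminus Z$. It returns $\Phi(u,b)$, which lies in $t/\ker Z$.

For each $\xi\in P\setminus Z$ and each pair $a\,\rho_\xi\,a'$, find a tuple $u$ with $\xi(u)=a$. Use $\Phi$ to change this one entry of $P(u)$ to $a'$. This gives $O(N)$ forks, all in $\ker Z$. By (F), these forks and the given generators of $\ker Y$ generate $\ker Z$. ∎

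For a view $Z$ of surjective features, let $Z^j$ list all quotients of its members that have at most $j$ values. Thus $Z^0$ is empty, and $Z^{d^2}$ contains $Z$ and is computed from it by a local stage.

The view $Z^j$ is thin over $\ker Z^{j-1}$. Indeed, if $\xi\in Z^j$ is nonconstant and $\mu$ is an atom of $B_\xi$, then $\xi/\mu$ has the same kernel as a member of $Z^{j-1}$. So $\xi(\ker Z^{j-1})\le\mu$.

**Proposition 12.** Given a chart of $R$ and any view $Z$, we can compute in time $O(N^\tau)$:

- **(a)** a handle for $Z$;
- **(b)** a chart whose $j$th layer, for $j\le d^2$, is the greedy basis of $Z^j$ over $\ker Z^{j-1}$.

*Proof.* (a) Apply Lemma 7 to obtain generators and a chart with thin layers $L_1,\dots,L_h$. Consider the grid of views
$$X_{i,j}=L_{\le i}\cup Z^j\qquad(0\le i\le h,\ 0\le j\le d^2).$$
Lemma 7 supplies handles when $j=0$. When $i=h$ the kernel is zero, and $E_h$ is a lifter. In the remaining cases,
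$$X_{i,j-1}\subseteq X_{i,j}\subseteq X_{i+1,j},$$
and the last view is thin over the kernel of the first. Lemma 11 therefore fills in the grid, with $j$ increasing and, for each $j$, with $i$ decreasing. The grid has bounded size, and a handle for $X_{0,d^2}$ gives one for $Z$.

(b) Let $V$ be the view of the coordinate projections. In the chain
$$Z^0\subseteq\dots\subseteq Z^{d^2}\subseteq Z^{d^2}\cup V^1\subseteq\dots\subseteq Z^{d^2}\cup V^d,$$
each view is thin over the kernel of its predecessor, and the last kernel is zero. Part (a) gives generators of all these kernels. Lemma 10 gives the greedy bases, which are free by Lemma 6. Part (a) then gives the lifters. ∎

## 6. Imposing many constraints at once

A *binary constraint* requires two given coordinates $i,j$ to lie in a given subset of $A_i\times A_j$ closed under $\varphi$.

**Proposition 13.** Suppose we are given a chart of $R_0\le A_1\times\dots\times A_N$ and $O(N)$ binary constraints. Let $R^*$ be the set of tuples of $R_0$ that satisfy them all. In time $O(N^\tau)$ we can either determine that $R^*$ is empty or compute a chart of $R^*$.

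In the latter case we also obtain a subset $U$ of the constraints that defines $R^*$ within $R_0$. If $R_0$ is isomorphic to a subalgebra of $D^n$, then $|U|\le2d^5n$.

*Proof.* We maintain a chart of some $R\le R_0$ and a set $U$ of *marked* constraints. The invariant is that every tuple of $R_0$ satisfying $U$ lies in $R$. Initially $R=R_0$ and $U=\emptyset$.

**Rounds.** At the start of a round, use Lemma 7 to compute the projection $B_e$ of $R$ onto the scope of each constraint $e$. Let $C_e\subseteq B_e$ be the part that $e$ allows. If some $C_e$ is empty, so is $R^*$. If $C_e=B_e$ for all $e$, then $R=R^*$, the set $U$ defines it, and we stop.

Otherwise apply Lemma 5 to every pair with $C_e\ne B_e$. The *type* of $e$ is the resulting case, (I) or (II), together with the target size $s=|B'|$. There are at most $2d^2$ types, and we process them in turn.

For a given type, let $\mathcal E$ consist of the constraints $e$ of that type for which the projection of the current $R$ is still $B_e$. We replace $R$ by a subalgebra $R'$ whose projection is strictly smaller than $B_e$ for *every* $e\in\mathcal E$.

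The maps from Lemma 5, for $e\in\mathcal E$, give a view $\Psi$ of features onto sharp algebras of size $s$. Apply Proposition 12(b) to $\Psi$. Let $L$ be the $s$th layer of the new chart, and put $\Theta=\ker\Psi^{s-1}$. Then $L\subseteq\Psi$ and
$$\Theta\wedge\ker L\le\ker\psi\qquad\text{for all }\psi\in\Psi.\tag{2}$$
By Lemma 3(a), $\psi(\Theta)\ne0$ for every $\psi\in\Psi$. By thinness, $\psi(\Theta)$ is the monolith.

**Case (I).** Each $e\in\mathcal E$ contributes one feature $\psi_e$. Mark those $e$ with $\psi_e\in L$, and put
$$R'=\{t\in R:\ \psi_e(t)\in\psi_e(C_e)\text{ whenever }\psi_e\in L\}.$$
This preserves the invariant. Lemma 9, with $L'=L$, gives a chart of $R'$.

On $R'$, every feature in $\Psi^{s-1}\cup L$ takes fewer than $s$ values. Let $e\in\mathcal E$ be arbitrary. If $\psi_e$ were still surjective on $R'$, then (2), restricted to $R'$, would contradict Lemma 3(a). So the projection for $e$ has shrunk.

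**Case (II).** Each $e\in\mathcal E$ contributes two features, and within $R$ it implies the equation $\psi_e=\psi'_e$. By Lemma 4(a), $L$ contains exactly one feature for each kernel occurring in $\Psi$. Using the joint images of features, rewrite the equation as $\xi'=\iota_e\circ\xi$, where $\xi,\xi'\in L$ and $\iota_e$ is an isomorphism. This equation already holds modulo the monolith throughout $R$.

Regard these equations as the edges of a multigraph on $L$. Choose a rooted spanning forest and mark the constraints of its edges. Let $R'\subseteq R$ be defined by the forest equations. This preserves the invariant.

Compose the isomorphisms along the paths from the roots. The forest equations become $\xi=\iota_\xi\circ\hat\xi$, where $\hat\xi$ is the root of the tree containing $\xi$. These equations also hold modulo the monolith throughout $R$. Lemma 9, with $L'$ the set of roots and $C_\xi=B_\xi$, gives a chart of $R'$.

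On $R'$, all features in one component have the same kernel. So $\psi_e$ and $\psi'_e$ have the same kernel on $R'$, for every $e\in\mathcal E$. Their kernels on $B_e$ differ, so the projection for $e$ has shrunk.

**Counting.** A constraint that holds throughout $R$ continues to do so. The projection for every other constraint loses an element in each round. Hence there are at most $d^2$ rounds and at most $2d^4$ replacements of $R$. Each takes time $O(N^\tau)$.

A replacement marks at most $|L|$ constraints, and the greedy basis $L$ gives a strict chain of congruences of length $|L|$. Suppose $R$ embeds in $D^n$. The kernels of the projections onto initial segments of the $n$ coordinates form a chain from $1$ to $0$. By (A2), each of its $n$ intervals has length less than $d$. By modularity, every chain of congruences has length at most $nd$. Thus $|U|\le2d^4\cdot nd$. ∎

**Corollary 14.** Consider an instance whose variables range over algebras of size at most $d$ and whose tables are subalgebras of the corresponding products. Let $N$ be the number of variables plus the sum of the arities, and suppose Lemma 8 has been applied to the tables.

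In time $O(N^\tau)$ we can either find the instance unsatisfiable or compute a chart of its solution set. Here solutions are written with one extra copy of a variable for each of its occurrences in a scope.

*Proof.* Let $R_0$ be the product of all variable domains and all tables, viewing the domains as unary tables. Concatenating their charts layer by layer gives a chart of $R_0$. Apply Proposition 13 to the equalities between each table coordinate and its variable. ∎

**Proof of Theorem 2.** An empty table makes the instance unsatisfiable. Otherwise, Lemma 8 and Corollary 14 give the sequential bound, and $E_0$ outputs a solution.

For the parallel bound, observe that the algorithm is a composition of boundedly many operations on data of polynomial size. Each is of one of the following kinds, all in logspace-uniform $\mathrm{NC}^2$.

- Bounded-size computations on all features, pairs of features or coordinates; selection from lists; and matrix products.
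- The elimination in Lemma 10. A vector is kept when it raises the rank of its predecessors. The coefficient of a basis vector $v_i$ in $v_j$ is the unique $\lambda$ for which $v_j-\lambda v_i$ lies in the span of the other basis vectors. The fields are bounded, and rank is in $\mathrm{NC}^2$ [15].
- Computing a spanning forest from graph distances, and composing bounded-size bijections along its paths. These are in NL and logspace, respectively.
- The table operations of Lemma 8. A feature is kept when two rows agree on all earlier features and differ on it. A lookup returns the first matching row. ∎

## 7. A canonical measure

For congruences $\alpha\le\beta$ of an algebra $R$, let $|\beta:\alpha|_t$ be the number of $\alpha$-classes in $t/\beta$.

Take a maximal chain of congruences $1=\alpha_0>\dots>\alpha_r=0$. Choose an $\alpha_1$-class uniformly, then an $\alpha_2$-class uniformly inside it, and so on. The resulting distribution on $R$ is
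$$\pi_R(t)=\prod_{i=1}^r|\alpha_{i-1}:\alpha_i|_t^{-1}.\tag{3}$$
It need not be uniform, since the classes of a congruence may differ in size.

The *signature* of $R\subseteq D^n$ is the set of triples $(i,a,b)$ for which two tuples of $R$, possibly equal, agree before position $i$ and have values $a,b$ there. By [3, Lemma 3.1], if $C\subsetneq R$ are both closed under $\varphi$, then the signature of $C$ is strictly smaller. So a strictly decreasing chain of closed subsets of $D^n$ has at most $nd^2$ steps.

**Lemma 15.**

- **(a)** The measure $\pi_R$ does not depend on the chain.
- **(b)** If $\alpha\le\beta$ and $|\beta:\alpha|_t\le d$, then $\pi_R(t/\alpha)\ge2^{-d}\,\pi_R(t/\beta)$.
- **(c)** If $R\le D^n$ and $C\subsetneq R$ is closed under $\varphi$, then $\pi_R(R\setminus C)\ge4^{-d}$.
- **(d)** Given a chart of $R\le A_1\times\dots\times A_N$, we can draw $O(N)$ independent samples from $\pi_R$ in expected time $O(N^\tau)$.

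*Proof.* (a) Permutability gives $|\alpha\vee\beta:\beta|_t=|\alpha:\alpha\wedge\beta|_t$. By the Jordan–Hölder theorem for modular lattices, the covering pairs of any two maximal chains can be matched through sequences of such transpositions. So the factors in (3) agree up to order.

(b) Use a maximal chain through $\beta$ and $\alpha$. Then $\pi_R(t/\beta)/\pi_R(t/\alpha)$ is the product of the indices $a_i=|\alpha_{i-1}:\alpha_i|_t$ between them. Each step splits $a_i-1$ new classes off the class of $t$, so $\sum_i(a_i-1)<d$. Now use $a_i\le2^{a_i-1}$.

(c) Take $(i,a,b)$ in the signature of $R$ but not of $C$. Partition $R$ by the first $i-1$ coordinates. By (b), the blocks containing a tuple with $i$th value $a$ have total measure at least $2^{-d}$. By (A2), each such block also contains a tuple with $i$th value $b$. Within the block, $C$ misses either all tuples with value $a$ or all tuples with value $b$. By (b), the missed part has conditional measure at least $2^{-d}$.

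(d) Use Lemma 7 to make the layers thin. By (A2), the kernels of the initial segments of the list of all features form a maximal chain, with possible repetitions.

Start with the output $t$ of $E_0$. For $s=1,\dots,h$, choose values $c_\xi\in\xi(t)/\rho_\xi$ independently and uniformly for $\xi\in L_s$, and replace $t$ by $E_s(L_{\le s-1}(t),c)$. By freeness, this is exactly the process defining (3). We run it for all samples together. ∎

The *key* of a table $S\le D^k$ is the set $F$ of positions $i$ such that two rows agree before $i$ and differ at $i$. Rows that agree on all key positions before $i$ agree on all positions before $i$.

**Lemma 16.** $|F|\le2^d\log_2|S|$.

*Proof.* Let $\kappa_i$ be the kernel of the projection onto the first $i$ positions. For $i\in F$, (A2) gives a value $a_i\in\mathrm{pr}_iS$ such that $|\kappa_{i-1}:\kappa_i|_t\ge2$ whenever $t_i=a_i$. Computing (3) along a maximal chain through all the $\kappa_i$ gives
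$$-\log_2\pi_S(t)\ge|\{i\in F:t_i=a_i\}|.$$
Take expectations under $\pi_S$. The left side becomes the entropy, which is at most $\log_2|S|$. By Lemma 15(b), the right side becomes at least $2^{-d}|F|$. ∎

## 8. Proof of Theorem 1

Put $\sigma=\|I\|$. After linear-time preprocessing, we may assume that no scope repeats a variable and no table is empty. We also assume $m\ge1$. All keys can be computed in time $O(\sigma)$ by partition refinement.

Let a constraint have table $S$ and key $F$. Its $i$th *piece* is its projection onto the positions $\{l\in F:l<i\}\cup\{i\}$. The *depth* of a piece is its arity minus one. We use three properties.

1. There are at most $\sigma$ pieces, and a piece of $S$ has depth $O(\log|S|)$, by Lemma 16.
2. Deleting the last position of a piece of depth $\delta\ge1$ gives a piece of depth $\delta-1$.
3. A constraint is equivalent to the conjunction of its pieces.

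For property 3, suppose $t$ satisfies all pieces and agrees with some row before position $i$. The $i$th piece supplies a row that agrees with $t$ at $i$ and at the earlier key positions. The two rows agree everywhere before $i$, so the second agrees with $t$ through position $i$. By induction, $t\in S$.

### The deterministic algorithm

Let $c=2d^5$. We process the pieces in order of depth. At the start of phase $\delta$, we have a set $U$ of at most $cn\delta$ pieces of depth less than $\delta$, equivalent to the set of all such pieces. If any call below reports an empty solution set, then $I$ is unsatisfiable.

Consider a piece $e$ of depth $\delta$, with variables $(\mathbf x,z)$ and table $T$. Let $A$ be the projection of $T$ onto its last coordinate. Let $\alpha$ be the image in $A$ of the kernel of the projection onto the other coordinates. By (A2), if $(\mathbf p,a)\in T$, then the values extending $\mathbf p$ form exactly the class $a/\alpha$.

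Introduce a new variable $y_e$ with domain $A/\alpha$. The piece is then expressed by two constraints:

- the *definition* $(\mathbf x,y_e)\in\{(\mathbf p,a/\alpha):(\mathbf p,a)\in T\}$;
- the binary *test* $(z,y_e)\in\{(a,a/\alpha):a\in A\}$.

By property 2, every solution of $U$ extends uniquely to a value of $y_e$ satisfying the definition. The test then holds exactly when the piece does.

During phase $\delta$ we maintain a set $U'$ of at most $cn$ pieces of depth $\delta$. Given $U$, it is equivalent to all pieces of depth $\delta$ read so far. Initially $U'=\emptyset$.

To update $U'$, read up to $n$ more pieces. Apply Corollary 14 to $U$ together with the definitions for $U'$ and for the new pieces. The resulting solution set is isomorphic to the solution set of $U$, so it embeds in $D^n$. Now apply Proposition 13 to the corresponding tests. It returns at most $cn$ tests that imply all the others, and their pieces form the new $U'$.

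At the end of the phase, add $U'$ to $U$. After the last phase, $U$ is equivalent to $I$, and we solve it by Corollary 14.

**Running time.** We build the tables and charts for all pieces and definitions once. A piece of $S_j$ costs $O(n|S_j|)$, so the total is $O(n\sigma)$.

A batch in phase $\delta$ has $N=O(n(\delta+1)^2)$. Let $m_\delta$ be the number of pieces of depth $\delta$. There are $O(\log\sigma)$ phases and $\tau\le3$. So the batches and the final call cost
$$O\Bigl(\sum_\delta\bigl(1+m_\delta/n\bigr)\,n^\tau(\delta+1)^6\Bigr)=O\Bigl(n^\tau\log^7\sigma+n^{\tau-1}\sum_\delta m_\delta(\delta+1)^6\Bigr).$$

By property 1, a piece of $S_j$ of depth $\delta$ has $(\delta+1)^6=O(|S_j|)$. Hence the last sum is $O(\sum_jk_j|S_j|)=O(\sigma)$.

We may assume $\varepsilon<1$. Since $n\le\sigma$, we have $n\log^7\sigma=O(n\sigma^{\varepsilon/2})=O(n^{\varepsilon/2}\sigma)$. Choosing $\tau\le\omega+\varepsilon/2$ proves Theorem 1(a). ∎

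### The randomized algorithm

For a set $K$ of pieces, define an instance $K^*$ as follows. For each original constraint with a piece in $K$, take its projection onto its key together with the last positions of its pieces in $K$. Then $I$ implies $K^*$, and $K^*$ implies $K$. Enlarging $K$ only strengthens $K^*$.

The instance $K^*$ has size at most $\sigma$ and total arity $O(|K|\log\sigma)$. It can be built, together with the charts of its tables, in time $O(\sigma)$.

Fix an integer $q>4$, and put
$$r=\lceil nd^2\sigma^{1/q}\rceil,\qquad \ell=\lceil2\cdot4^d\ln\sigma\rceil.$$
An *attempt* starts with $K=\emptyset$ and with $H$ the set of all pieces. It repeats the following steps $2q$ times, stopping early if $H$ becomes empty.

1. Add $r$ independent uniform samples from $H$ to $K$.
2. Apply Corollary 14 to $K^*$. If it is unsatisfiable, report that $I$ is unsatisfiable.
3. Draw $\ell$ independent solutions of $K^*$ from the canonical measure. Delete from $H$ every piece satisfied by all of them.

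Finally, check one of the last sampled solutions against $I$. Output it if it is a solution, and otherwise start a new attempt. Every answer is correct.

**Success probability.** Fix $H$ and $K$ at the start of an iteration. Let $p_i$ be the expected fraction of $H$ not implied by $K$ after $i$ draws in Step 1. The sequence $p_i$ is nonincreasing, and $p_i$ is the probability that the next draw strictly shrinks the solution set of $K$. That set can shrink at most $nd^2$ times. Hence
$$rp_r\le\sum_{i<r}p_i\le nd^2,$$
so $p_r\le\sigma^{-1/q}$.

Step 3 deletes all implied pieces. Each iteration therefore multiplies the expected size of $H$ by at most $\sigma^{-1/q}$. The probability that the loop finishes with $H\ne\emptyset$ is at most $\sigma\cdot\sigma^{-2}=1/\sigma$.

By Lemma 15(c), a piece not implied by $K^*$ is deleted in a given iteration with probability at most $(1-4^{-d})^\ell\le\sigma^{-2}$. The probability of any such deletion is at most $2q/\sigma$.

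If neither event occurs, the attempt either reports unsatisfiability or ends with $K^*$ implying every piece. In the second case it outputs a solution. So an attempt succeeds with probability at least $1/2$ when $\sigma\ge4q+2$. Smaller instances are solved by brute force.

**Running time.** Steps 1 and 2 and the sampling in Step 3 take expected time $O(\sigma+(r\log\sigma)^\tau)$, by Corollary 14 and Lemma 15(d).

The deletions take time $O(\sigma+n\ell)$, because $\ell$ bits fit in $O(1)$ words. For each variable and value, form the bit mask of the samples that give the variable that value. Scan each row of each table from left to right, maintaining the mask of the samples that agree with the row on the earlier key positions. At position $i$, intersect this mask with the mask for the row's $i$th entry. The union of these intersections over all rows is the set of samples satisfying the $i$th piece. This uses $O(1)$ word operations per table entry.

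Since $\tau\le3$, an attempt takes expected time $O(\sigma+n^\tau\sigma^{4/q})$. The weighted AM–GM inequality gives
$$n^\tau\sigma^{4/q}\le\sigma+n^{\tau/(1-4/q)}.$$
Choose $\tau$ and $q$ so that $\tau/(1-4/q)\le\omega+\varepsilon$. The expected number of attempts is at most two, which proves Theorem 1(b). ∎
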